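\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calP}{\mathcal P}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}

\begin{document}

\title{Small eigenvalues on degenerating analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M_s$, $s\to0$, be a degenerating real analytic family of compact submanifolds of Euclidean space. We prove that every positive eigenvalue of the Hodge Laplacian either stays away from zero or is comparable to a product of rational powers of $s$, $\log(1/s)$, $\log\log(1/s)$, and so on. The degree of the forms is arbitrary, and no assumption is made on the singularities or the dimension of the limit. The iterated logarithms are necessary: we exhibit a semialgebraic family of four-tori with an eigenvalue of order $1/\log\log(1/s)$. The proof iterates the Poincar\'e lemma for weighted $L^2$ forms on a cone.
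\end{abstract}

\section{Introduction}
When a family of compact Riemannian manifolds degenerates, some positive eigenvalues of the Laplacian may tend to zero. For algebraic families with the induced metric this was studied by Gromov \cite{Gr}, who estimated the number of small eigenvalues on functions in terms of the degree. It is natural to ask next how fast these eigenvalues vanish, and what happens for differential forms.

Exact rates are known when the geometry of the degeneration can be described explicitly. In the adiabatic limit of a fibration they are even powers of the parameter, determined by the Leray spectral sequence \cite{MM}, \cite{Fo}; see \cite{Lo} for collapse with bounded curvature. For holomorphic families of curves with reduced singular fibre, Dai and Yoshikawa \cite{DY} showed that the small eigenvalues on functions have order $1/\log(1/|s|)$. A general algebraic family pinches and collapses at many nested scales, and no model for its metric is available. Valette's work on subanalytic Lipschitz geometry gives Poincar\'e inequalities for $L^p$ forms on arbitrary bounded subanalytic manifolds when $p$ is large or close to $1$ \cite{V3}. The case $p=2$ involves borderline exponents, and these are responsible for the logarithms below.

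In this paper we determine the form of the rate for arbitrary subanalytic families. Throughout, subanalytic means globally subanalytic; this includes all semialgebraic sets. Let $M_s\subset\RR^N$, $s\in S$, be a subanalytic family of compact smooth $n$-dimensional submanifolds, possibly with boundary, contained in a fixed ball. We use the induced metric and absolute boundary conditions, and write $\lambda_{k,j}(s)$ for the $j$-th positive eigenvalue of the Hodge Laplacian on $k$-forms. If $S=(0,s_0)$, we call the family \emph{smooth} when its total space is a smooth manifold with boundary, on which $s$ is a proper submersion, also along the boundary. Put
\[
L_1=\log(1/s),\qquad L_{i+1}=\log L_i,
\]
and write $A\asymp B$ if $A/B$ is bounded above and below by positive constants. Our main result is the

\medskip
\noindent{\bf Theorem:} (\S5.1, Theorem \ref{th:one}) {\it For a smooth family and all $k,j$, either $\lambda_{k,j}(s)$ is bounded away from zero as $s\to0$, or
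\[
\lambda_{k,j}(s)\asymp s^{a_0}L_1^{a_1}\cdots L_d^{a_d},\qquad a_0,\dots,a_d\in\QQ .
\]
Only finitely many sequences of exponents occur.}
\medskip

There is also a version with any number of parameters (\S5.1, Theorem \ref{th:many}). The following case is of particular interest.

\medskip
\noindent{\bf Corollary:} {\it The conclusion holds for the fibres $f^{-1}(s)$ of any proper real analytic function on a real analytic manifold, with the metrics induced by any smooth metric on that manifold. It also holds along each ray for a proper holomorphic map from a Hermitian manifold onto a disc, whether or not the central fibre is reduced.}
\medskip

The theorem applies equally to the Neumann eigenvalues of semialgebraic domains with thin necks. As far as we know, it was not previously known in this generality that a small eigenvalue has an order of vanishing at all. One might expect that $s^{a_0}L_1^{a_1}$ always suffices, as it does for volumes, but we prove the

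\medskip
\noindent{\bf Proposition:} (\S5.2, Proposition \ref{pr:example}) {\it There is a smooth semialgebraic family of four-tori in $\CC^4$ whose Laplacian on $1$-forms has an eigenvalue comparable to $1/\log\log(1/s)$.}
\medskip

The method comes from the treatment of edge singularities by Hunsicker and Mazzeo \cite{HM}, which builds on Cheeger's work \cite{Ch}. They consider a whole scale of weighted $L^2$ de Rham complexes. On a cone, the weight carried by a class on the link decides from which end the radial homotopy operator must integrate, and what survives is a finite dimensional complex. We apply this repeatedly, beginning with the smallest scale, and keep track of the \emph{norm} on the surviving complex. That norm supplies the weights for the next step. The main point is that a class of weights built from powers and iterated logarithms is preserved in the process.

The functional analysis is collected in \S2. The Poincar\'e lemma for a discrete model of an iterated cone is proved in \S3, by elementary means. In \S4 we reduce weighted complexes on $\RR^N$ to this model, using two theorems of Valette. In \S5 we let the weight concentrate on $M_s$. We determine eigenvalues only up to bounded factors, and we do not give a closed formula for the exponents.

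\section{Small eigenvalues for normed complexes}
All objects below depend on a parameter, and the constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ do not. An object is \emph{fixed} if it is drawn from a finite list independent of the parameter. A normed complex is a complex of real vector spaces with a norm in each degree; its differential need not be bounded.

\begin{definition}
A normed complex $\calC$ is \emph{dominated} by $\calC'$ if there are chain maps $R:\calC\to\calC'$, $E:\calC'\to\calC$ and a homotopy $K$ with $1-ER=dK+Kd$, such that each of these three maps $L$ satisfies $|L\omega|\lesssim|\omega|+|d\omega|$.
\end{definition}

The three maps are then bounded for the graph norms, so domination is transitive. For $0<\sigma\le1$, let $\gamma_\calC(\sigma)$ be the infimum of all $\gamma$ such that for each $\beta\in\calC$ there is a $\beta'\in\calC$ with
\begin{equation}\label{eq:gamma}
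\sigma|\beta'|+|d(\beta-\beta')|\le\gamma\,(\sigma|\beta|+|d\beta|).
\end{equation}
This number is small when $\sigma$ lies deep in a gap between singular values of $d$.

\begin{lemma}\label{le:gamma}
If $\calC$ is dominated by $\calC'$, then $\gamma_\calC(\sigma)\lesssim\gamma_{\calC'}(\sigma)+\sigma$.
\end{lemma}
\begin{proof}
Given $\beta$, let $b=R\beta$. Then $|db|\lesssim|d\beta|$ and $\sigma|b|+|db|\lesssim\sigma|\beta|+|d\beta|$. Choose $b'$ for $b$ as in (\ref{eq:gamma}), and put $\beta'=Eb'+Kd\beta$. Then $d(\beta-\beta')=Ed(b-b')$ has norm $\lesssim|d(b-b')|$, and
$\sigma|\beta'|\lesssim\sigma|b'|+|d(b-b')|+\sigma|d\beta|$.
\end{proof}

We also need some linear algebra. A \emph{diagonal} norm has the form $\sum w_i|v_i|$, with weights $w_i>0$.

\begin{lemma}\label{le:lin}
Fix an ordering of the weights of a diagonal norm on a fixed space.
\begin{itemize}
\item[i)] The induced norm on a fixed subquotient is equivalent to a diagonal norm in a fixed basis, with weights among the $w_i$.
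\item[ii)] Suppose the space is a fixed complex $(V,\del)$ and the basis is homogeneous. After a fixed change of basis, the norm is equivalent to the diagonal norm with the same weights, and $V$ is a direct sum of \emph{singles} $\RR e$ and \emph{pairs} $\RR e\oplus\RR e'$ with $\del e=e'$.
\end{itemize}
If the inequalities of the ordering hold only up to a factor $e^\Delta$, the same statements hold with constants $e^{O(1+\Delta)}$.
\end{lemma}
\begin{proof}
Consider fixed changes of basis which rescale each vector and add to it vectors that are earlier in the ordering. Such a change alters the diagonal norm by a factor $e^{O(1+\Delta)}$. By Gaussian elimination, one of them turns two given nested subspaces into coordinate subspaces, which proves i). The existence of one which splits a complex into singles and pairs is Barannikov's normal form \cite{Ba}.
\end{proof}

Taking the dual bases for all orderings in i), we see that a subquotient norm satisfies
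\begin{equation}\label{eq:dual}
|v|\asymp\sum_\ell|\ell(v)|/|\ell|_*,
\end{equation}
where $\ell$ runs over a fixed finite set of functionals and $|\ell|_*$ is the dual norm. Moreover each $|\ell|_*$ is comparable to some $1/w_i$. In case ii), let $\sigma_i$ be the ratios $|e'|/|e|$ for the pairs. Taking for $\beta'$ the part of $\beta$ along those $e$ with $\sigma_i>\sigma$ gives
\begin{equation}\label{eq:finite}
\gamma_V(\sigma)\lesssim\max_i\,\min(\sigma/\sigma_i,\ \sigma_i/\sigma).
\end{equation}

\section{De Rham theory and iterated cones}
We first introduce the class of weights, then the model complex, and finally show how to remove one radial variable from the model.

\subsection{Logarithmic weights}
Write $\lg t=\log(1+|t|)$. A \emph{term} is a function on some $\RR^r$ obtained from the coordinates by rational linear combinations, absolute values and $\lg$. Terms are Lipschitz, and are closed under composition, $\max$ and $\min$. Suppose the parameter set comes with a map $c$ to $\RR^r$.

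\begin{definition}
A function $F$ of the parameter and of further variables $u$ is \emph{expressible} if there are finitely many terms $f$ such that, at each point, $F=f(c,u)+O(1)$ for one of them. It is \emph{admissible} in $u$ if in addition $|F(u)-F(u')|\lesssim1+|u-u'|$.
\end{definition}

Nothing is assumed about the sets on which the different terms are used. Variables which are being held constant are appended to $c$, and functions of an integer variable are extended to real values by rounding. The \emph{depth} of a term in a variable $t$ is the largest number of nested symbols $\lg$ applied to an occurrence of $t$. The depth of an expressible function is the largest depth in its list of terms.

A finite nonempty set $\Theta$ of terms in $c$ defines points of the $t$-line. These points and the midpoints between neighbours cut the line into \emph{half-bands}. On each, we let $\theta$ be the nearest point of $\Theta$ and put $\varrho=|t-\theta|$. The next lemma is a coarse analogue of the preparation theorem of Lion and Rolin \cite{LR}.

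\begin{lemma}\label{le:prep}
Let $F$ be admissible in $t$ on an interval $I$, of depth $d$. There is a $\Theta$ such that, on the intersection of $I$ with each half-band,
\[
F=\alpha\varrho+G(\lg\varrho),
\]
where $\alpha\in\QQ$ is fixed. If $d\ge1$ then $G$ is admissible of depth at most $d-1$. If $d=0$ then $G$ is within $O(1)$ of an expressible constant.
\end{lemma}
\begin{proof}
We first show by induction on terms that
\begin{equation}\label{eq:prep}
f(c,t)=\alpha\varrho+g(c,\lg\varrho)+O(1)
\end{equation}
on each half-band. Here $g$ is a fixed term of smaller depth than $f$, and is independent of $\varrho$ if $f$ has depth $0$.

Whenever we enlarge $\Theta$ we also add the midpoints of all old pairs, so that the new half-bands refine the old ones. This preserves (\ref{eq:prep}) and the slope in $t$, because for any $\theta'\in\Theta$
\begin{equation}\label{eq:near}
\lg(t-\theta')=\max\big(\lg\varrho,\ \lg(\theta-\theta')\big)+O(1).
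\end{equation}
Coordinates and linear combinations are now clear, as are $|f|$ and $\lg f$ when $\alpha=0$.

Suppose $\alpha\ne0$, and put $b_0=g(c,0)/\alpha$ and $b=-g(c,\lg b_0)/\alpha$. Then $|b|=|b_0|+O(\lg b_0)$, so $\lg b=\lg b_0+O(1)$ and $\alpha b+g(c,\lg b)=O(1)$. For every $\epsilon>0$ we have
\begin{equation}\label{eq:slow}
|\lg a-\lg a'|\le\epsilon|a-a'|+C_\epsilon .
\end{equation}
Hence
\begin{equation}\label{eq:root}
|f-\alpha(\varrho-b)|\le\tfrac12|\alpha|\,|\varrho-b|+O(1).
\end{equation}
Add all the terms $\theta\pm b$ to $\Theta$. On each new half-band $|f|=\pm f+O(1)$ with a constant sign, and $\lg f=\lg(t-\theta')+O(1)$ for some $\theta'\in\Theta$. By (\ref{eq:near}) this completes the induction.

Now prepare all the terms $f_i$ in the list for $F$. Add to $\Theta$ the approximate zeros, found as above, of the differences $f_i-f_j$ with nonzero slope. By (\ref{eq:root}), terms with different slopes then differ by at least a constant multiple of $\varrho$, up to $O(1)$. Since $F$ has bounded jumps, it follows terms with a single slope $\alpha$ on the part $\varrho\ge C$ of a half-band. The remaining part has bounded length and affects only the error.

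Define $G(\lg\varrho)=F-\alpha\varrho$. It is expressible by the corresponding terms $g_i$. On a range where $\lg\varrho$ varies by at most $1$, it has bounded jumps and stays within $O(1)$ of a bounded number of constants. Its oscillation there is therefore $O(1)$, so $G$ is admissible. If $d=0$, the last argument applies to the whole half-band.
\end{proof}

\begin{corollary}\label{co:closure}
Let $F$ be admissible in $t\in I$.
\begin{itemize}
\item[i)] If $I$ is an interval of integers with expressible endpoints, then $\max_IF$, $\min_IF$ and $\log\sum_Ie^F$ are expressible.
\item[ii)] $I$ splits into boundedly many intervals, on each of which $F$ is within $O(1)$ of a monotone function.
\item[iii)] There are finitely many terms in $c$ such that, on each interval between their consecutive values, one of the following holds for all $t<t'$:
\[
F(t')-F(t)\le-\tfrac14(t'-t)+O(1),\qquad F(t')-F(t)\ge-\tfrac34(t'-t)-O(1).
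\]
\item[iv)] If $I$ is unbounded above, then for $t$ sufficiently large (depending on the parameter)
\[
F=y+a_0t+a_1\log t+a_2\log\log t+\dots+O(1),
\]
where the sum is finite, the $a_i\in\QQ$ are fixed, and $y$ is expressible in $c$ alone.
\end{itemize}
\end{corollary}
\begin{proof}
By (\ref{eq:slow}), increments of $F$ on a half-band differ from those of $\alpha\varrho$ by at most $\epsilon|t-t'|+O(1)$. This gives iii).

The other statements follow by induction on the depth. If $\alpha\ne0$, then $F$ is monotone up to $O(1)$, and its extrema and $\log\sum e^F$ are given up to $O(1)$ by values at the endpoints. If $\alpha=0$, the statements on extrema and monotonicity reduce to those for $G$.

For sums we use the comparable quantity $\sup e^F+\int e^F$. Let $J$ be the part of $I$ in a half-band with $\alpha=0$. If $d=0$, or if $\lg\varrho$ varies by at most $1$ on $J$, the logarithm of this quantity is a value of $F$ plus $\lg|J|+O(1)$. Otherwise the substitution $t'=\lg\varrho$ turns it, up to a bounded factor, into the same quantity for $G(t')+t'$, which has smaller depth.

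For iv), use the last half-band, on which $\lg\varrho=\log t+o(1)$ as $t\to\infty$.
\end{proof}

If $F$ is jointly admissible in $t$ and other variables, the three functions in i) are admissible in those variables and in the endpoints of $I$. We may thus also maximize or minimize over several variables in turn.

\subsection{The model complex}
Let $T$ be a large integer, which is one of the coordinates of $c$. Give $[0,T]^m$ its decomposition into unit cubes, and write $\tau_k(u)=u_1+\dots+u_k$, with $\tau_0=0$. The numbers $e^{-\tau_1}\ge\dots\ge e^{-\tau_m}$ play the role of the radial variables of an iterated cone.

\begin{definition}
A \emph{model of rank $m$} is given by a fixed finite dimensional complex $(V,\del)$ with norms
\[
|v|_u\asymp\sum_i w_i(u)\,|\ell_i(v)|
\]
at the integer points $u\in[0,T]^m$. Here the $\ell_i$ are fixed homogeneous functionals spanning $V^*$, and each $\log w_i$ is admissible in $u$. Its complex is $B=C^*([0,T]^m)\otimes V$, with norm
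\[
|\omega|^2=\sum_F\Big(|\omega(F)|_u\prod_{k\in I}e^{\tau_k(u)}\Big)^2,
\]
where the cube $F$ has lowest vertex $u$ and set of directions $I$.
\end{definition}

No bound on $\del$ is assumed. A model of rank $0$ is simply a normed complex $V$ with expressible $\log w_i$.

\subsection{Preparations for the Poincar\'e lemma}
Let $B$ be a model of rank $m\ge1$. Write $u=(x,t)$, $X=[0,T]^{m-1}$ and $\delta=e^{-\tau_{m-1}(x)}\le1$. Then $B=C^*(X)\otimes Y$, where $Y=V\otimes C^*([0,T])$. The differential is a sum $d_X+d_Y$, $d_Y=\del+d_t$, of anticommuting operators.

For each $x$ the complex $Y$ has an $\ell^2$ norm $|\cdot|_x$, in which the vertex $t$ carries $|\cdot|_{x,t}$ and the edge $[t,t+1]$ carries $\kappa|\cdot|_{x,t}$, with $\kappa=e^t/\delta$. Put
\[
\|\eta\|_x=|\eta|_x+\delta|d_Y\eta|_x .
\]
These norms change by bounded factors under unit steps in $x$.

Apply Corollary \ref{co:closure} iii) to all the $\log w_i$. Truncate the resulting terms to $[0,T]$, adjoin $0$ and $T$, and sort them to get terms $0=\hat t_0\le\dots\le\hat t_q=T$ in $(c,x)$. The \emph{nodes}
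\[
t_a(x)=\big\lfloor(1-q/T)\,\hat t_a+a\big\rfloor,\qquad 0\le a\le q,
\]
increase strictly from $0$ to $T$ and are within $O(1)$ of the $\hat t_a$. Thus they are admissible in $x$, and the alternative iii) holds for each $\log w_i$ on each $[t_a,t_{a+1}]$.

Let $V'=V\otimes C^*([0,q])$. Define a surjective chain map $R_x:Y\to V'$ by recording the values at the nodes and the sums over the edges between consecutive nodes. Let $|\cdot|'_x$ be the quotient of the norm $\|\cdot\|_x$.

\begin{proposition}\label{pr:quot}
The complex $V'$ with the norms $|\cdot|'_x$ defines a model $B'$ of rank $m-1$.
\end{proposition}
\begin{proof}
Let $x,x'$ be adjacent. Let $\psi$ send $t_a(x')$ to $t_a(x)$ for each $a$ and fix the other integers. It induces a chain map $\psi^*$ of $Y$, by summing over the edges between $\psi(t)$ and $\psi(t+1)$. This map is bounded, since $\psi$ moves points a bounded distance, and $R_{x'}\psi^*=R_x$. Hence $|\cdot|'_x\asymp|\cdot|'_{x'}$. It remains to prove (\ref{eq:dual}) for $|\cdot|'_x$ and to show that each $\log|\ell|_*$ is expressible. We hold $x$ constant.

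\smallskip
\emph{Two scalar problems.} Let $\mathsf m$ and $\mathsf b$ be weights with admissible logarithms on the vertices and edges of an integer interval $[\alpha,\beta]$, $\alpha<\beta$. Put
\[
\mathsf M(\alpha,\beta)=\Big(\sum_{\alpha\le t<\beta}\mathsf m^2\Big)^{1/2},\qquad
\mathsf R(\alpha,\beta)=\Big(\sum_{\alpha\le t<\beta}\mathsf b^{-2}\Big)^{1/2}.
\]
Below $|\cdot|$ is the $\ell^2$ norm on scalar cochains. The first problem is to minimize $|\mathsf bv|$ over $1$-cochains with sum $z$. The answer is $|z|/\mathsf R(\alpha,\beta)$.

The second is to find the minimum $\mathsf N(z_0,z_1)$ of $|\mathsf mf|+|\mathsf b\,d_tf|$ over $0$-cochains with $f(\alpha)=z_0$ and $f(\beta)=z_1$. Composing $f$ with a $1$-Lipschitz function that fixes $0$ does not increase this expression. If $z_0\ge z_1\ge0$, truncation at $z_1$ therefore gives
\[
\mathsf N(z_0,z_1)\asymp(z_0-z_1)\,\mathsf N(1,0)+z_1\,\mathsf N(1,1).
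\]
If the signs differ, we use the positive and negative parts instead. So $\mathsf N$ is equivalent to the quotient of the diagonal norm on $\RR^3$ with weights $\mathsf N(1,0)$, $\mathsf N(0,1)$, $\mathsf N(1,1)$, under the map taking the basis to these three vectors. Furthermore
\begin{align*}
\mathsf N(1,0)&\asymp\min_{\alpha<t\le\beta}\big(\mathsf M(\alpha,t)+1/\mathsf R(\alpha,t)\big),\\
\mathsf N(1,1)&\asymp\min\big(\mathsf M(\alpha,\beta),\ \mathsf N(1,0)+\mathsf N(0,1)\big),
\end{align*}
and $\mathsf N(0,1)$ is given by the mirror image of the first formula. The upper bounds come from constants and from the functions that descend to zero on $[\alpha,t]$ with least energy. For the lower bounds, consider the first and last vertices, if any, where $f\le1/2$. By Corollary \ref{co:closure}, the logarithms of all these scalar quantities are admissible in $(\alpha,\beta)$.

\smallskip
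\emph{One interval.} A \emph{pattern} is a total ordering of the symbols $w_i$ and $\delta w_i$. Its \emph{defect} on $[\alpha,\beta]$ is the least $\Delta\ge0$ such that all its inequalities hold there up to the factor $e^\Delta$. Given a pattern, Lemma \ref{le:lin} splits $V$ into singles and pairs, with weights among the $w_i$. All equivalences in this paragraph have constants $e^{O(1+\Delta)}$. We compute the quotient of $\|\cdot\|$ on $[\alpha,\beta]$ with respect to the two end values and the edge sum.

A single of weight $a$ gives the second problem with $(\mathsf m,\mathsf b)=(a,\delta a\kappa)$, and the first with $\mathsf b=a\kappa$. A pair $\del e=e'$ with weights $a,a'$ occupies three degrees. The lowest gives the second problem with $(\mathsf m,\mathsf b)=(a+\delta a',\delta a\kappa)$. The highest gives the first with $\mathsf b=a'\kappa$. In the middle degree, let $v$ be the edge coefficient of $e$ and $f$ the vertex coefficient of $e'$. With a suitable sign for $f$, the norm is
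\[
|a\kappa v|+|a'f|+|\delta a'\kappa(v-d_tf)| .
\]
According as the pattern has $\delta a'\le a$ or $a\le\delta a'$, this is equivalent to
\[
|a\kappa v|+|a'f|+|\delta a'\kappa\,d_tf|\quad\mbox{or}\quad
|\delta a'\kappa v'|+|a'f|+|a\kappa\,d_tf|,
\]
where $v'=v-d_tf$. Since $\sum v'=\sum v-f(\beta)+f(\alpha)$, in both cases we obtain one problem of each type after a fixed linear change of the data.

\smallskip
\emph{All intervals.} Let $\nu$ be a subdivision of $[0,T]$ by boundedly many integers, including the nodes, with a pattern on each subinterval. Let $\Delta(\nu)$ be the largest defect. The norm $\|\cdot\|_x$ is equivalent to the sum of its restrictions to the closed subintervals, and these share only their end values. Hence $|\cdot|'_x$ is equivalent, with constants $e^{O(1+\Delta(\nu))}$, to a norm $|\cdot|_\nu$ which is a fixed subquotient of a diagonal norm whose weights are the scalar quantities above.

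By Corollary \ref{co:closure} ii), applied to the differences of the logarithms of the symbols, there is a choice with $\Delta(\nu)=O(1)$. This proves (\ref{eq:dual}).

The points of this subdivision need not be expressible, so we eliminate them. Keep the patterns, the nodes and the order of the points, and let the other points of $\nu$ vary. Let $H(\nu)$ be the logarithm of the dual norm of $\ell$ for $|\cdot|_\nu$. Up to $O(1)$ it is minus the logarithm of one of the scalar quantities, and it changes by $O(1)$ when those logarithms do. Thus $H$ is admissible in $\nu$, and so is $\Delta$. For some integer $C$ and every $\nu$ we have $\big|\log|\ell|_*-H(\nu)\big|\le C(1+\Delta(\nu))$. Consequently
\[
\log|\ell|_*=\min_\nu\big(H(\nu)+C\Delta(\nu)\big)+O(1),
\]
which is expressible by Corollary \ref{co:closure} i).
\end{proof}

\subsection{Poincar\'e lemma}
\begin{theorem}\label{th:poincare}
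The model $B$ is dominated by $B'$.
\end{theorem}
\begin{proof}
Over a cube $F$ of $X$ we use the nodes, the norms and the value of $\delta$ at its lowest vertex. Let $\|\cdot\|$ be the norm on $B$ obtained by using $\|\cdot\|_x$ in the fibres. Each direction of $X$ carries a factor at most $1/\delta$, so $|\delta\,d_X\omega|\lesssim|\omega|$. Therefore
\begin{equation}\label{eq:graph}
|\delta\,d\omega|\lesssim\|\omega\|\lesssim|\omega|+|d\omega| .
\end{equation}

Define the radial homotopy $K_a$ as follows. The cochain $K_a\omega$ vanishes on edges in the $t$ direction, and its value on $F\times\{t\}$ is the oriented sum of $\omega$ over $F\times[t_a,t]$, with the usual tensor product sign. Then $K_a$ anticommutes with $\del$, and $d_tK_a+K_ad_t$ is the identity minus evaluation at $t_a$. Also $(d_XK_a+K_ad_X)\omega$ is independent of $t$. Its value on $F$ is a signed sum, over the facets $F'$ of $F$, of the sums of $\omega$ over $F'\times[t_a(F'),t_a(F)]$.

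It follows that $P_a=1-dK_a-K_ad$ and $K_a-K_{a+1}$ take values in $C^*(X)\otimes V$, regarded as the cochains constant in $t$. They satisfy
\[
d(K_a-K_{a+1})+(K_a-K_{a+1})d=P_{a+1}-P_a,
\]
so together they define a chain map $R:B\to B'$. We have $R=R^0+R^1$, where $R^0$ is $R_x$ on each cube, and $R^1$ is the facet term, which raises the degree in $X$.

To estimate $R^1$, let $x,x'$ be equal or adjacent. For $\eta\in Y$, let $h\eta$ be the $0$-cochain in $t$, supported on the nodes, whose value at $t_a(x)$ is the sum of $\eta$ over $[t_a(x'),t_a(x)]$. These sums have bounded length. Comparing vertex and edge weights gives $|h\eta|+\delta|d_th\eta|\lesssim\delta|\eta|$. Also
\[
|\del h\eta|\le|hd_Y\eta|+|hd_t\eta|\lesssim\delta|d_Y\eta|+|\eta| .
\]
Thus $\|h\eta\|\lesssim\delta\|\eta\|$. The factor $\delta$ compensates for the extra direction of $F$, and so $|R^1\omega|'\lesssim\|\omega\|$. By (\ref{eq:graph}), $R$ satisfies the required bound.

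Choose on each cube a linear right inverse $J^0$ of $R^0$ with $\|J^0b\|\lesssim|b|'$. Since $R^1J^0$ is nilpotent, $J=J^0(1+R^1J^0)^{-1}$ is a right inverse of $R$ with the same bound.

On $\ker R$ all the $K_a$ agree. Their common value $K$ satisfies $dK+Kd=1$. It preserves $\ker R$, since $K\omega$ vanishes on the edges and at the nodes. We claim that
\begin{equation}\label{eq:hardy}
|K\omega|\lesssim|\delta\,\omega|,\qquad\omega\in\ker R .
\end{equation}
It suffices to treat one functional $\ell_i$ on one interval $[t_a,t_{a+1}]$. In the first case of Corollary \ref{co:closure} iii) we sum from $t_a$, and in the second from $t_{a+1}$. In either case the kernel relating the edge $t'$ to the vertex $t$ is
\[
\frac{\delta\,w_i(t)}{e^{t'}w_i(t')}\lesssim\delta\,e^{-|t-t'|/4},
\]
and Young's inequality gives (\ref{eq:hardy}).

Finally, $dJ-Jd$ takes values in $\ker R$. Hence $E=J-K(dJ-Jd)$ is a chain map with $RE=1$. By (\ref{eq:graph}) and (\ref{eq:hardy}), $|Eb|\lesssim|b|'+|db|'$. The chain map $1-ER$ takes values in $\ker R$, so $K(1-ER)$ is a homotopy from it to zero, and this has the required bound too.
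\end{proof}

Applying the theorem $m$ times, and then Lemmas \ref{le:gamma} and \ref{le:lin} and (\ref{eq:finite}), we obtain the

\begin{corollary}\label{co:model}
For any model $B$ there are boundedly many numbers $\sigma_i>0$, with expressible logarithms, such that for $0<\sigma\le1$
\[
\gamma_B(\sigma)\lesssim\sigma+\max_i\,\min(\sigma/\sigma_i,\ \sigma_i/\sigma).
\]
\end{corollary}

\section{Weighted complexes on Euclidean space}
We now show that de Rham complexes on $\RR^N$ with subanalytic weights are dominated by models.

\subsection{Subanalytic families}
We use the following three results. All sets, functions and families in them are subanalytic, and all constants are uniform in $s$.

\begin{itemize}
\item[(S1)] If the sets $A_s\subset\RR^N$ have empty interior, there are bi-Lipschitz homeomorphisms $h_s$ of $\RR^N$ such that $h_s(A_s)$ lies in the union of the graphs of finitely many Lipschitz functions $\xi_{i,s}:\RR^{N-1}\to\RR$. See \cite[\S3.1]{V1} and \cite[\S4]{V2}.
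\item[(S2)] If $f_s\ge0$ is a family of functions on $\RR^N$, there are families of sets $W_{j,s}$ and a finite partition of $S\times\RR^N$, on each piece of which
\[
f_s(x)\asymp a(s)\prod_j\dist(x,W_{j,s})^{\alpha_j}.
\]
The function $a$ and the exponents $\alpha_j\in\QQ$ depend on the piece. See \cite[Lemma 4.3]{V2}.
\item[(S3)] If $a(s,\eps)>0$, there is a function $p(s)>0$ such that for each $s$ the ratio $a(s,\eps)/(p(s)\eps^q)$ tends to $1$ as $\eps\to0$, for some $q$ in a finite subset of $\QQ$. This is the leading term of the Puiseux expansion with parameters; see \cite{Mi}.
\end{itemize}

\subsection{Logarithmic coordinates}
The parameter is now $(s,\eps)$ with $0<\eps<1/2$. Put $T=\lceil2\log(2/\eps)\rceil$ and $J_a=[(a-1)T,aT]$. The way (S1) and (S2) are combined in the next proof follows \cite[\S2]{V4}.

\begin{proposition}\label{pr:coord}
Let $f_1,\dots,f_l\ge0$ be uniformly Lipschitz functions on $\RR^N$, subanalytic jointly with the parameter. There are a box $Z=\prod_{j=1}^N[0,q_jT]$ with fixed $q_j$, a locally bi-Lipschitz homeomorphism $\Xi$ of $Z$ onto a neighbourhood of the closed unit ball, and locally Lipschitz functions $\mu_j(z_1,\dots,z_j)\in[0,T]$, with these properties.
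\begin{itemize}
\item[i)] The pullback of the Euclidean metric is equivalent to $g=\sum e^{-2\mu_j}dz_j^2$.
\item[ii)] For $z_j\in J_a$, the function $\mu_j$ is monotone in $z_j$, in a direction depending only on $a$, with $\frac12\le|\del_j\mu_j|\le1$. For $i<j$ we have $|\del_i\mu_j|\lesssim e^{\mu_j-\mu_i}$.
\item[iii)] The functions $\mu_j$ and $\log(\eps+f_i\circ\Xi)$ are admissible in $z$. Here $c$ consists of $T$ and the logarithms of finitely many positive subanalytic functions of $(s,\eps)$.
\end{itemize}
\end{proposition}
\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Apply (S2) to each $\eps+f_i$. As these functions are positive, we may replace each set $W$ by the boundary of its closure. Apply (S1) to the union of the sets $W$ and the boundaries of the pieces. After a translation and a fixed dilation, $h$ maps the unit ball into the ball of radius $1/8$. We use $h$ as a change of coordinates, and write points as $(x,y)\in\RR^{N-1}\times\RR$.

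Arrange the $\xi_i$ in increasing order, let $\bar\xi_i$ be their truncations to $[-\frac14,\frac14]$, and adjoin $\bar\xi_0=-\frac14$ and $\bar\xi_m=\frac14$. For $|y|\le\frac14$,
\begin{equation}\label{eq:dist}
\dist((x,y),W)\asymp\min_i\big(|y-\bar\xi_i(x)|+g_{W,i}(x)\big).
\end{equation}
Here $g_{W,i}$ is $|\xi_i-\bar\xi_i|$ plus the distance to the projection of $W\cap\operatorname{graph}\xi_i$, and empty intersections are omitted. Apply the inductive hypothesis to all the functions $|\bar\xi_i-\bar\xi_j|$, $g_{W,i}$ and $f_j(x,\bar\xi_i(x))$. This expresses $x$ in terms of $z_1,\dots,z_{N-1}$.

The graphs of the functions $\bar\xi_i+i\eps$ bound $m$ bands, of thickness $\eta_i=\eps+\bar\xi_{i+1}-\bar\xi_i$. Let $q_N=2m$, and assign two consecutive intervals $J_a$ to the lower and upper halves of each band. Let $v\in[0,T]$ be the distance from $z_N$ to their common endpoint, and put
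\[
\bar\mu=-\log(e^{-T}+\eta_i/2)\in[0,T/2],\qquad\mu_N=\max(\bar\mu+v/2,\ v).
\]
Thus $\mu_N$ increases from $\bar\mu$ to $T$. Let $y$ be the point in the corresponding half of the band at distance $e^{-\mu_N}-e^{-T}$ from its boundary. This defines $\Xi$. Since
\[
e^{-\mu_N}|d\bar\mu|\le|d\eta_i|\lesssim|dx|,
\]
properties i) and ii) follow. Also $\bar\mu=-\log\eta_i+O(1)$, so $\mu_N$ is admissible.

It remains to treat $\eps+f_j$ along a segment of length at most $1$ in $Z$, on which $z_N$ stays in one $J_a$. Let $\rho=e^{-\mu_N}$, let $i$ be the index of the adjacent graph, and let $C_1$ be a large constant. If $\rho\le C_1\eps$ somewhere on the segment, then $\rho\lesssim\eps$ throughout, and $\eps+f_j\asymp\eps+f_j(x,\bar\xi_i(x))$.

Otherwise $y$ stays in $[-\frac14,\frac14]$, at distance at least $\rho/2$ from all the $\bar\xi_k$. The image of the segment then lies in one piece of the partition, and by (\ref{eq:dist})
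\[
\dist((x,y),W)\asymp\min_k\,\max\big(\rho,\ \eps+|\bar\xi_i-\bar\xi_k|,\ \eps+g_{W,k}\big).
\]
In both cases $\log(\eps+f_j)$ is given on the segment, up to $O(1)$, by a single term in admissible functions and the $\log a(s,\eps)$. This proves iii).
\end{proof}

\subsection{Reduction to the model}
Let $\varphi$ be admissible on $Z$. Let $\calA$ be the complex of forms $\omega$ on the interior of $Z$ such that $\omega$ and $d\omega$ have finite norm, where $|\omega|^2=\int e^{2\varphi}|\omega|_g^2\,dz$. The order of the lengths $e^{-\mu_j}$ varies from point to point, whereas in a model the last direction is always the shortest. We therefore sort them.

\begin{proposition}\label{pr:reduce}
The complex $\calA$ is dominated by a model of rank $N$.
\end{proposition}
\begin{proof}
Let $\tau_1(z)\le\dots\le\tau_N(z)$ be the $\mu_j(z)$ in increasing order, and put $u_k(z)=\tau_k(z)-\tau_{k-1}(z)$. Consider the boxes
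\[
P=\prod_{j=1}^N\big([1,q_j]\times[1,N]\big),\qquad\calP=P\times[0,T]^N,
\]
divided into unit cubes, with coordinates $(a_j,b_j)$ and $u$. For $z\in Z$, let $g_z$ be the metric $g$ frozen at $z$. Define a constant metric on $\calP$ by
\[
G_z=\sum_je^{-2\mu_j(z)}(da_j^2+db_j^2)+\sum_ke^{-2\tau_k(z)}du_k^2,
\]
and write $|Q|_z$ for the $G_z$-volume of a cube $Q$ of any dimension.

\smallskip
\emph{Two maps.} Let $\vartheta$ be $0$ on $(-\infty,-1]$, $1$ on $[1,\infty)$ and linear in between. Define $\Psi:Z\to\calP$ by
\[
a_j=1+\sum_{a=1}^{q_j-1}\vartheta(z_j-aT),\qquad b_j=1+\sum_{i\ne j}\vartheta(\mu_j-\mu_i),\qquad u=u(z).
\]
Since $|d\mu_j|_g\lesssim e^{\mu_j}$, the differential of $\Psi$ at $z$ is bounded from $g_z$ to $G_z$.

For a face $F$ of $P$ and an integer point $u$, put
\[
D(F,u,z)=\sum_k|u_k-u_k(z)|+\max_{(a,b)}\sum_j\big(\dist(z_j,J_{a_j})+|\mu_j(z)-\tau_{b_j}(z)|\big),
\]
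the maximum being over the vertices of $F$. For a cube $Q$ of $\calP$ which is the product of $F$ and a cube with lowest vertex $u$, we write this as $D(Q,z)$. Let $Q(z)$ be the smallest closed cube containing $\Psi(z)$. If $a$ and $b$ are obtained by rounding $a_j(z)$ and $b_j(z)$ in either direction, then $\dist(z_j,J_a)\le1$ and $|\mu_j(z)-\tau_b(z)|\le1$. Hence
\begin{equation}\label{eq:good}
D(Q,z)=O(1)\quad\mbox{for all faces $Q$ of $Q(z)$.}
\end{equation}

Define $\Phi:\calP\to Z$ on a vertex $(a,b,u)$ recursively. Let $\Phi_j$ be the point of $J_{a_j}$ at which $\mu_j(\Phi_1,\dots,\Phi_{j-1},\cdot\,)$ is closest to $\tau_{b_j}(u)$. Extend $\Phi$ multi-affinely to the cubes.

\begin{claim}
Let $D=D(Q,z)$. Then $\Phi(Q)$ lies within Euclidean distance $O(1+D)$ of $z$. On $Q$, the differential of $\Phi$ from $G_z$ to $g_z$ has norm $e^{O(1+D)}$.
\end{claim}

Both parts are proved by induction on the coordinate $j$. For a vertex of $Q$, let $z_j'$ be the point of $J_{a_j}$ nearest to $z_j$. By induction and admissibility,
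\[
\mu_j(\Phi_1,\dots,\Phi_{j-1},z_j')=\tau_{b_j}(u)+O(1+D).
\]
The lower bound on the slope now gives $|\Phi_j-z_j|\lesssim1+D$.

Next take an edge of $Q$, of $G_z$-length $\ell$, and let $\Delta_j$ be the absolute change of $\Phi_j$ along it. We must show that $e^{-\mu_j(z)}\Delta_j\le e^{O(1+D)}\ell$. If the edge changes $a_j$, $b_j$, or some $u_k$ with $k\le b_j$, then $\ell\ge e^{-\mu_j(z)-D}$ and the first part suffices. Otherwise the interval $J_{a_j}$ and the target $\tau_{b_j}(u)$ are the same at both ends. Proposition \ref{pr:coord} ii) then gives
\[
\Delta_j\le e^{O(1+D)}\sum_{i<j}e^{\mu_j(z)-\mu_i(z)}\Delta_i,
\]
and induction proves the claim.

\smallskip
\emph{The model.} Take $V=C^*(P)$, with the coordinate functionals and the weights
\[
w_F(u)=\max_z\ e^{\varphi(z)-A\,D(F,u,z)}/|F|_z .
\]
Here $z$ runs over the integer points of $Z$, and $A$ is a large fixed integer. By Corollary \ref{co:closure} i), $\log w_F$ is admissible. We obtain a model $B=C^*(\calP)$, and denote by $w(Q)$ the total weight of a cube $Q$ in its norm.

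\smallskip
\emph{Smoothing.} For $v\in(0,1)^N$, let $\Gamma_v(z)_j=(1-1/(q_jT))z_j+v_j$. Let $S\omega$ be the average of $\Gamma_v^*\omega$ against a fixed smooth compactly supported probability density. The linear homotopies from the identity to $\Gamma_v$ have bounded displacement and diagonal derivatives with entries in $[\frac12,1]$. Since $\mu_j\ge0$, they give a bounded homotopy from $1$ to $S$ on $\calA$. The form $S\omega$ is smooth on $Z$. For an integer point $z'$, let $H(z')$ be the supremum of $e^\varphi|S\omega|_g$ over the points whose coordinates differ from those of $z'$ by at most $1$. Then $\sum H(z')^2\lesssim|\omega|^2$.

\smallskip
\emph{The chain maps.} Put $(R\omega)(Q)=\int_Q\Phi^*S\omega$. Given $Q$, let $z$ realize the maximum defining its weight, and let $D=D(Q,z)$. By the claim,
\[
w(Q)\,|R\omega(Q)|\lesssim e^{(C-A)D}\max\{H(z'):|z'-z|\lesssim1+D\},
\]
with $C$ independent of $A$. For these $z'$ we have $|u-u(z')|\lesssim1+D$. So for large $A$ the right side is $\lesssim\max_{z'}e^{-|u-u(z')|}H(z')$. Squaring and summing over $Q$ shows that $R$ is bounded.

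Let $Wb$ be the multi-affine Whitney form of a cochain $b$ \cite{Wh}, and put $Eb=\Psi^*Wb$. By (\ref{eq:good}), $w(Q)\gtrsim e^{\varphi(z)}/|Q|_z$ for all faces $Q$ of $Q(z)$. Hence at almost every $z$
\[
e^{\varphi}|Eb|_g\lesssim\max_{Q\subset Q(z)}w(Q)\,|b(Q)| .
\]
By the claim, the set of $z$ with $Q\subset Q(z)$ has bounded diameter. Thus $E$ is bounded.

We have used here that $\Psi^*$ commutes with $d$ on forms which are smooth on each cube and compatible on faces. To see this, first pull back by a smooth self-map of $\calP$ which retracts a thin neighbourhood of each integer coordinate value to that value. The resulting form is smooth. Then pass to the limit, noting that $d\Psi$ is tangent to $Q(z)$ almost everywhere.

\smallskip
\emph{The homotopy.} On $[0,1]$, the operator
\[
\eta_0+\eta_1\,dt\longmapsto\int_0^t\eta_1-t\int_0^1\eta_1
\]
is a homotopy from the identity to the Whitney projection, and it vanishes at the endpoints. Tensor products give a homotopy $h$ from $1$ to $W\!\int$ on $\calP$, acting cube by cube. It is bounded in the supremum norm of $G_z$ on each cube, because all edges have $G_z$-length at most $1$. By (\ref{eq:good}) and the claim, $\Psi^*h\Phi^*S$ is a bounded homotopy from $(\Phi\Psi)^*S$ to $ER$.

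Finally, $\Phi\Psi$ has bounded displacement, and its differential is bounded for $g_z$. The linear homotopy from the identity to $\Phi\Psi$ therefore gives a homotopy from $S$ to $(\Phi\Psi)^*S$ which is bounded pointwise by nearby values of $H$. The sum of the three homotopies is the required $K$.
\end{proof}

\section{Small eigenvalues for subanalytic families}
\subsection{Orders of magnitude}
We return to the family $M_s$ of the introduction. After a dilation it lies in the ball of radius $1/2$.

\begin{theorem}\label{th:many}
There are positive subanalytic functions $p_1,\dots,p_r$ on $S$, finitely many terms $f_i$, and constants $\lambda_0,C>0$ with the following property. For every $s$ and every eigenvalue $\lambda\in(0,\lambda_0]$ of the Hodge Laplacian of $M_s$, there is an $i$ with
\[
\big|\log\lambda-f_i\big(\log p_1(s),\dots,\log p_r(s)\big)\big|\le C .
\]
\end{theorem}
\begin{proof}
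Write $M=M_s$, and consider on $\RR^N$ the weight
\[
w_\eps=\eps^{n+1}\big(\eps+\dist(\cdot,M)\big)^{-N-1},
\]
with weighted $L^2$ norm $|\cdot|_\eps$. Apply Proposition \ref{pr:coord} to $\dist(\cdot,M)$. The map $\Xi$ identifies the weighted de Rham complex of a neighbourhood of the unit ball with a complex $\calA_\eps$ as in \S4.3, with $2\varphi=\log w_\eps\circ\Xi-\sum\mu_j$. By Proposition \ref{pr:reduce}, Lemma \ref{le:gamma} and Corollary \ref{co:model}, for small $\eps$
\begin{equation}\label{eq:upper}
\gamma_{\calA_\eps}(\sigma)\lesssim\sigma+\max_i\,\min(\sigma/\sigma_i,\ \sigma_i/\sigma),
\end{equation}
where the $\log\sigma_i$ are expressible in $c(s,\eps)$.

Let $\lambda=\sigma^2\le1$ be a positive eigenvalue. We claim that
\begin{equation}\label{eq:lower}
\gamma_{\calA_\eps}(\sigma)\gtrsim1
\end{equation}
for all sufficiently small $\eps$. How small may depend on $s$ and $\lambda$, but the constant does not.

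In some degree there is a coexact eigenform $\beta$ with eigenvalue $\lambda$ and $\|\beta\|_M=1$. It is smooth up to the boundary, and $\langle d\beta'',d\beta\rangle=\sigma^2\langle\beta'',\beta\rangle$ for all smooth $\beta''$. Writing $\sigma^2=\langle d\beta'',d\beta\rangle+\langle d(\beta-\beta''),d\beta\rangle$, we find
\begin{equation}\label{eq:test}
\sigma\le\sigma\|\beta''\|_M+\|d(\beta-\beta'')\|_M .
\end{equation}

Extend $\beta$ to a slightly larger manifold, pull it back by the normal projection, and cut it off. This gives a smooth compactly supported form $\tilde\beta$ on $\RR^N$ which restricts to $\beta$, and for which $|\tilde\beta|=|\beta|$ and $|d\tilde\beta|=|d\beta|$ at the points of $M$. Now
\[
w_\eps\lesssim\sum_{j\ge0}2^{-j}(2^j\eps)^{n-N}\,\mathbf 1_{\{\dist(\cdot,M)\le2^j\eps\}} .
\]
For continuous compactly supported $\psi\ge0$, the quantity $\rho^{n-N}\int_{\dist(\cdot,M)\le\rho}\psi$ is bounded in $\rho$, and its upper limit as $\rho\to0$ is $\lesssim\int_M\psi$. So for small $\eps$ we have $\sigma|\tilde\beta|_\eps+|d\tilde\beta|_\eps\lesssim\sigma$.

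For a form $\eta$ on the unit ball, let $\iota_\eps\eta$ be the restriction to $M$ of its convolution with a standard mollifier of radius $\eps$. This operator commutes with $d$. For small $\eps$, every $\eps$-ball meets $M$ in volume $\lesssim\eps^n$, and hence $\|\iota_\eps\eta\|_M\lesssim|\eta|_\eps$. Also $\iota_\eps\tilde\beta\to\beta$ in $C^1$. Choose $\beta'$ for $\tilde\beta$ as in (\ref{eq:gamma}), and put $\beta''=\iota_\eps\beta'$ in (\ref{eq:test}). We get $\sigma\lesssim\gamma_{\calA_\eps}(\sigma)\,\sigma+o(1)$, which proves (\ref{eq:lower}).

If $\lambda_0$ is small, then (\ref{eq:upper}) and (\ref{eq:lower}) imply that for every sufficiently small $\eps$ we have $\sigma\asymp\sigma_i$ for some $i$. Put $t=\log(1/\eps)$. By (S3), for large $t$ each coordinate of $c(s,\eps)$ is within $O(1)$ of a fixed rational linear combination of $t$ and some $\log p_l(s)$. So the \emph{constant} function $\log\lambda$ is admissible in $t$ on a half-line, with the $\log p_l(s)$ as the remaining coordinates. Apply Corollary \ref{co:closure} iv). All the $a_i$ must vanish, and so $\log\lambda$ is expressible in the $\log p_l(s)$.
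\end{proof}

\begin{theorem}\label{th:one}
Let $M_s$, $0<s<s_0$, be a smooth family. For all $k$ and $j$, either $\lambda_{k,j}(s)$ is bounded away from zero as $s\to0$, or
\[
\lambda_{k,j}(s)\asymp s^{a_0}L_1^{a_1}\cdots L_d^{a_d}
\]
with rational exponents. Only finitely many sequences of exponents occur.
\end{theorem}
\begin{proof}
Each $p_l$ in Theorem \ref{th:many} is comparable to a rational power of $s$ near $0$. Thus $f_i(\log p(s))$ is within $O(1)$ of a term in $L_1$. By Corollary \ref{co:closure} iv), its exponential is comparable to a monomial $m_i(s)$ of the stated form. So for small $s$, every eigenvalue in $(0,\lambda_0]$ lies in one of finitely many intervals $[m_i/C,\,Cm_i]$.

The ratio of two distinct monomials tends to $0$ or $\infty$. For small $s$, the intervals belonging to distinct monomials which tend to zero are therefore disjoint from one another. They also lie strictly below a positive constant which bounds $\lambda_0$ and all the other intervals from below. By Ehresmann's theorem the family is locally trivial, so the Betti numbers are constant and $\lambda_{k,j}$ is continuous in $s$. Hence it either remains in one of these intervals or remains above that constant.
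\end{proof}

To deduce the corollary in the introduction, embed the total space real analytically in $\RR^N$, by the theorem of Grauert and Morrey. By properness, the fibres over a short interval $(0,s_0)$ form a bounded subanalytic family. It is smooth because critical values are isolated. The given metrics and the induced Euclidean metrics are uniformly quasi-isometric, and this changes each positive eigenvalue by a bounded factor \cite{Do}.

\subsection{An iterated logarithm}
We end with an example, in which circle factors are used to produce a borderline weight. Let $M_s\subset\CC^4$, $0<s<1$, be the image of the torus under
\[
(x,y,\theta_1,\theta_2)\longmapsto\big(e^{ix},\ re^{iy},\ re^{i\theta_1},\ \rho e^{i\theta_2}\big),
\]
where
\[
r=(s^2+\sin^2x)^{1/2},\qquad\rho=r\,(r^2+1-\cos y)^{1/2}.
\]
This is a smooth semialgebraic family.

\begin{proposition}\label{pr:example}
As $s\to0$, the Laplacian on $1$-forms of $M_s$ has an eigenvalue comparable to $1/\log\log(1/s)$.
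\end{proposition}
\begin{proof}
The metric is $g_0+r^2d\theta_1^2+\rho^2d\theta_2^2$, where $g_0$ is a metric in $(x,y)$ uniformly equivalent to $dx^2+r^2dy^2$. The forms $u(x,y)\,d\theta_2$ are exactly the $1$-forms which are invariant under both rotations and odd under $\theta_2\mapsto-\theta_2$. So they are preserved by the Laplacian, and they are coclosed. Taking $|y|\le\pi$, their squared norm and their energy are comparable to
\[
\int u^2w\,dx\,dy\quad\mbox{and}\quad\mathcal E(u)=\int(u_x^2+r^{-2}u_y^2)\,w\,dx\,dy,\qquad w=\frac r{r+|y|} .
\]
We estimate the first positive eigenvalue of this scalar problem. Put
\[
m(x)=\int w\,dy\asymp r\log(3/r),\qquad\Lambda=\int_0^{\pi/2}\frac{dx}m\asymp\log\log(1/s).
\]

For the upper bound, let $u=\int_0^xdx/m$ for $|x|\le\pi/2$, extended by $u(\pi-x)=u(x)$. It has mean zero, $\mathcal E(u)=4\Lambda$, and $\int u^2w\gtrsim\Lambda^2$. So the eigenvalue is $\lesssim1/\Lambda$.

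For the lower bound, let $\bar u(x)$ be the $w$-weighted mean of $u$ in $y$. Since $w$ decreases in $|y|$, the Cauchy--Schwarz inequality gives $\int|u-u(x,0)|^2w\,dy\lesssim\int u_y^2w\,dy$. The same bound then holds for $u-\bar u$. Since $|\del_x\log w|\lesssim1/r$, differentiating $\bar u$ yields $\int m\,(\bar u')^2dx\lesssim\mathcal E(u)$. The squared oscillation of $\bar u$ is therefore $\lesssim\Lambda\,\mathcal E(u)$. The total mass of $w$ is bounded, so $\int u^2w\lesssim\Lambda\,\mathcal E(u)$ for $u$ of mean zero. Thus the eigenvalue is $\gtrsim1/\Lambda$.
\end{proof}

\end{document}
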